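\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Gibbons and De Giorgi for general potentials]{The problems of Gibbons and De Giorgi for general double-well potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{heteroclinic connection, Gibbons' conjecture, De Giorgi's conjecture, degenerate wells, phase transitions}

\begin{abstract}
We prove Gibbons' conjecture for $\Delta u=W'(u)$ in every dimension and for every locally Lipschitz nonlinearity. In the same generality, we show that bounded entire minimizers are one-dimensional if $n\le7$, and that monotone solutions with constant limits are one-dimensional if $n\le8$. No nondegeneracy, convexity or monotonicity of $W$ near its wells is assumed. For systems the situation is the opposite. We construct a smooth potential with a single well that has a nonconstant bounded minimizer in the plane. Hence the density estimates and one-dimensional symmetry both fail for general vector double-well potentials, even if the minimizing connection is unique.
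\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
We study nonconstant bounded solutions $u\in C^2(\R^n)$ of
\begin{equation}\label{eq}
\Delta u=W'(u)\quad\text{in }\R^n,\qquad W\in C^{1,1}_{loc}(\R).
\end{equation}
We write $x=(x',x_n)$, $a_-=\inf u$, $a_+=\sup u$, and
\[
J(u;\Omega)=\int_\Omega\Big\{\frac12|\nabla u|^2+W(u)\Big\}dx .
\]
We call $u$ a \emph{minimizer} if $J(u;B)\le J(v;B)$ for every ball $B$ and every $v$ with $a_-\le v\le a_+$ and $v=u$ on $\partial B$.

We say that $W$ is a \emph{double-well potential} on $[a_-,a_+]$ if
\begin{equation}\label{dw}
W'(a_\pm)=0,\qquad W(a_-)=W(a_+)<W(s)\quad\text{for }a_-<s<a_+ .
\end{equation}
In this case $q''=W'(q)$ has an increasing solution with $q(\pm\infty)=a_\pm$, unique up to translation. This is the \emph{heteroclinic connection}. The problem is to decide when
\begin{equation}\label{1d}
u(x)=q(e\cdot x+b)\quad\text{for some unit vector $e$ and some }b\in\R .
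\end{equation}

\subsection{Motivation}
For $W=\frac14(1-u^2)^2$, Gibbons conjectured that \eqref{1d} holds whenever $u\to\pm1$ uniformly as $x_n\to\pm\infty$. De Giorgi conjectured that it holds whenever $\partial_nu>0$ and $n\le8$.

The heuristics behind these conjectures have two ingredients, and neither involves the behavior of $W$ near its wells. The first is the convergence of transition layers to minimal surfaces \cite{M87}. The second is the one-dimensional connection problem. Sourdis \cite{S} solved it for systems by an argument that needs no condition at the wells, and he asked how far that argument extends to elliptic problems in cylinders. His main tool is an asymptotic maximum principle: a minimizer that is close to a well at both ends of an interval stays close to it in between, however long the interval is.

It is therefore natural to ask which parts of the theory in $\R^n$ hold for general potentials. A general $W$ may vanish to infinite order at $a_\pm$, and it may have local minima accumulating there. Then $q$ can approach its limits very slowly, through infinitely many secondary layers, and the equation has no comparison principle near the wells.

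\subsection{Known results}
In low dimensions no condition at the wells is needed. Ghoussoub and Gui \cite{GG} proved De Giorgi's conjecture for $n=2$ and Gibbons' conjecture for $n\le3$. De Giorgi's conjecture for $n=3$ was proved by Ambrosio and Cabr\'e \cite{AC}, and for all $W\in C^2$ by Alberti, Ambrosio and Cabr\'e \cite{AAC}.

As far as we know, all results in higher dimensions use structure at the wells. Gibbons' conjecture was proved in \cite{BBG,BHM,F} when $W$ is convex near $a_\pm$. For nondegenerate wells, Savin \cite{Sa} proved \eqref{1d} for minimizers if $n\le7$, and for monotone solutions with limits $a_\pm$ if $n\le8$. Wang \cite{W} gave a second proof, which applies to solutions of unit density at infinity. These dimensions are optimal \cite{dPKW,LWW}. Wells of subquadratic power type are treated in \cite{SZ}, and density estimates for some degenerate wells are proved in \cite{DFV}. For the quartic potential, recent preprints classify stable solutions in $\R^3$ \cite{CFFFS,LLW} and in $\R^7$ \cite{O}, which removes the assumption on the limits.

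For systems, \eqref{1d} can fail when there are two minimizing connections \cite{ABG}. Under conditions at the wells, minimizers satisfy a maximum principle \cite{AF1} and the density estimates of Caffarelli and C\'ordoba \cite{CC,AF2}. Related energy bounds and Liouville theorems can be found in \cite{S1,S2}.

\subsection{The main result}
\begin{thm}\label{main}
Let $W\in C^{1,1}_{loc}(\R)$ be arbitrary, and let $u$ be a nonconstant bounded solution of \eqref{eq}. Assume one of the following.
\begin{itemize}
\item[(i)] $n\ge2$, and $u(x',x_n)\to a_\pm$ as $x_n\to\pm\infty$, uniformly in $x'$.
\item[(ii)] $2\le n\le7$, and $u$ is a minimizer.
\item[(iii)] $2\le n\le8$, $\partial_nu>0$, and $u(x',x_n)\to a_\pm$ as $x_n\to\pm\infty$ for each $x'$.
\end{itemize}
Then \eqref{dw} and \eqref{1d} hold.
\end{thm}

Our second result, Theorem \ref{thmV}, shows that the corresponding statement for vector minimizers is false. There is a smooth potential on $\R^9$ with exactly one zero that admits a nonconstant bounded minimizer on $\R^2$, with energy $o(R)$ in $B_R$. In particular, the asymptotic maximum principle of \cite{S} does not extend to large planar domains.

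\subsection{Method of proof and outline of the paper}
We prove Theorem \ref{main} by improvement of flatness, but only on a fixed band $\{|q^{-1}(u)|\le T\}$. Nothing quantitative is proved about the tails of $u$. Suppose that a level set is touched by a ball of radius $r$. We show that at the contact point the defect in Modica's inequality is at most $n/r$ times the energy of the part of $q$ beyond that level (Lemma \ref{ball}). This energy is small for every potential. Together with Modica's inequality itself, the bound acts as a boundary condition on the band, and it forces contact points into the interior.

From Savin \cite{Sa} we take the idea of touching with modified profiles and measuring the contact set, as in the Alexandrov--Bakelman--Pucci estimate. We use that estimate once, with an asymptotically sharp constant. This replaces the covering argument and the Harnack inequality for level sets.

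For systems we place a long tube of almost vanishing potential, with longer and longer cross-sections, so that it converges to the well. Such a tube fits into a small ball when it is coiled, as in Nash's embeddings. A vortex that winds around the tube is pushed away from the well near its core. We prove this with the ball construction of Jerrard \cite{J} and Sandier \cite{San}.

Section \ref{sec2} contains the proof of Theorem \ref{main}. Section \ref{sec3} deals with systems. Balls in $\R^{n-1}$ are denoted by $B'_r$.

\section{Proof of the main result}\label{sec2}

\subsection{Normalization}
After an affine change of $u$ and the addition of a constant to $W$, we have $a_\pm=\pm1$ and $\min_{[-1,1]}W=0$. Modica's inequality \cite{M85}, in the form proved in \cite{CGS,FV}, states that
\begin{equation}\label{mod}
\xi:=W(u)-\tfrac12|\nabla u|^2\ge0 .
\end{equation}
It implies that $r^{1-n}J(u;B_r(x))$ is nondecreasing in $r$ \cite{M89}. If $W(c)=W'(c)=0$, then \eqref{mod} gives $|\nabla u|\le C|u-c|$, so $u$ omits the value $c$. Hence $W>0$ in $(-1,1)$.

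Put $\sigma=\int_{-1}^1\sqrt{2W}$. We claim that $W(\pm1)=W'(\pm1)=0$, that
\begin{itemize}
\item[(P)] every sequence $R_j\to\infty$ has a subsequence along which $u(R_j\,\cdot)\to\pm1$ locally uniformly in $\{\pm e\cdot x>0\}$, for some unit vector $e$,
\end{itemize}
and that one of the following holds:
\begin{itemize}
\item[(S)] for each $\theta<1$, the coordinate $x_n$ is bounded on $\{|u|\le\theta\}$, and (P) holds with $e=e_n$;
\item[(U)] $R^{1-n}J(u;B_R)\to\sigma|B_1'|$ as $R\to\infty$.
\end{itemize}
Note that (P) implies $W'(\pm1)=0$, because suitable translates of $u$ converge to the constants $\pm1$.

In case (i), (P) and (S) are clear, and $\nabla u\to0$ uniformly as $|x_n|\to\infty$. We have
\[
\partial_n\big(W(u)+\tfrac12|\nabla'u|^2-\tfrac12(\partial_nu)^2\big)=\operatorname{div}'(\partial_nu\,\nabla'u).
\]
Integrate over $B'_R\times(-l,l)$, divide by $|B_R'|$, and let first $R$ and then $l$ tend to infinity. This gives $W(1)=W(-1)$, so both vanish.

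In case (iii), $u$ is a minimizer, since its translates in $x_n$ foliate $\R^n\times(-1,1)$; see \cite{AAC}. So in cases (ii) and (iii) we have $J(u;B_R)\le CR^{n-1}$, and the Modica--Mortola theorem \cite{M87} applies. It needs no condition at the wells. Along a subsequence, $u(R_j\,\cdot)$ converges in $L^1_{loc}$ to a function with values in $\{W=0\}$. This function equals $1$ on a perimeter minimizing set $E$ and $-1$ elsewhere, and the rescaled energy measures converge to $\sigma|D\chi_E|$. (To compare $u$ with a recovery sequence $v$, interpolate across a suitably chosen shell $A$ of unit width. This costs at most $C\{J(u;A)+J(v;A)+\int_A|u-v|\}=o(R_j^{n-1})$.)

If $|u(x)|\le\theta<1$, monotonicity gives $J(u;B_r(x))\ge c(\theta)r^{n-1}$ for $r\ge1$. Therefore $0\in\partial E$, both $1$ and $-1$ are zeros of $W$, and the convergence is locally uniform off $\partial E$. By monotonicity, $E$ is a cone. A minimizing cone is a half-space if $n\le7$, and also if $n=8$ and it is monotone in one direction \cite{G,Sa}. This proves (P) and (U).

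From now on we use only the properties just listed. In particular \eqref{dw} holds and $|u|<1$. Let $q'=\sqrt{2W(q)}$ with $q(0)=0$, and set
\[
\phi=q^{-1}(u),\qquad \omega=(q')^2,\qquad S(t)=\int_{-\infty}^t\omega ,
\]
so that $S(\infty)=\sigma$. Then
\begin{equation}\label{phi}
|\nabla\phi|\le1,\qquad \xi=\frac{\omega(\phi)}2\big(1-|\nabla\phi|^2\big),\qquad
\Delta\phi=\frac{\omega'}{2\omega}(\phi)\big(1-|\nabla\phi|^2\big).
\end{equation}
We translate so that $\phi(0)=0$.

\subsection{Tangent balls}
\begin{lem}\label{ball}
Let $x\in\partial B_r(y)$ and $\phi(x)=t$. Suppose there is a continuous path $y(s)$, $s\ge0$, with $y(0)=y$, such that $\phi<t$ on $\overline{B}_r(y(s))$ for all $s>0$, and $u\to-1$ uniformly on these balls as $s\to\infty$. Then
\[
\xi(x)\le\frac{nS(t)}r .
\]
\end{lem}

\begin{proof}
Let $\theta=q(t)$. Minimize $J(\,\cdot\,;B_r)$ among functions with values in $[-1,\theta]$ that equal $\theta$ on $\partial B_r$. The maximum of two minimizers is a minimizer, so there is a largest one, $v$, and it is radial. As the solution of an obstacle problem, it lies in $W^{2,p}(B_r)$ for all $p<\infty$. Since $W'(-1)=0$, it solves the equation in $\{v<\theta\}$, and $v>-1$ by the strong maximum principle.

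We have $(\Delta v-W'(v))\nabla v=0$ almost everywhere, so Pohozaev's identity holds. Using the competitor $q(t-r+|\cdot|)$, we obtain
\begin{align*}
r|\partial B_r|\Big(W(\theta)-\frac12v'(r)^2\Big)&=\int_{B_r}\Big\{\frac{n-2}2|\nabla v|^2+nW(v)\Big\}\\
&\le nJ(v;B_r)\le nS(t)|\partial B_r| .
\end{align*}

For large $s$ we have $u<v(\cdot-y(s))$ on $\overline B_r(y(s))$. Decrease $s$. A first contact at some $s>0$ would occur at a point where $v<\theta$. The two functions would then agree on a component of $\{v<\theta\}$, so $u=\theta$ on the boundary of that component, which is excluded. Hence $u\le v(\cdot-y)$ in $\overline B_r(y)$, with equality at $x$. It follows that $|\nabla u(x)|\ge v'(r)\ge0$, and the lemma is proved.
\end{proof}

\subsection{Improvement of flatness}
Given $T$, let $\Sigma=\{|\phi|\le T\}$. We say that $u$ is \emph{$(a,r)$-flat} if, for some unit vector $e$,
\[
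|\phi-e\cdot x|\le a\quad\text{on }\Sigma\cap B_r,\qquad \pm\phi(\pm re/2)>0 .
\]
If also $T+a<r/4$, connectedness gives $\pm\phi>T$ on $B_r\cap\{\pm e\cdot x>T+a\}$.

Put $a_T=\infty$ if (U) holds. Otherwise put $a_T=1+\sup_\Sigma|\phi-x_n|$, which is finite by (S).

\begin{pro}\label{imp}
There are $T,\delta,R_0>0$ with the following property. Let $R\ge R_0$ and $0<a\le\min\{\delta R,a_T\}$. If $u$ is $(8^ka,4^kR)$-flat for all integers $k\ge0$, then $u$ is $(a/8,R/4)$-flat.
\end{pro}

\begin{proof}
Suppose not. Then for each $T$ there is a sequence of counterexamples $(a,R)$ with $R\to\infty$ and $a/R\to0$. For each of them we rotate coordinates so that the direction of flatness at scale $R$ is $e_n$. We take $T$ so large that
\[
\tau:=\max\{S(1-T),\ \sigma-S(T-1)\}\le\sigma/8,
\]
and we put $\eps=4n\tau/\sigma$. Thus $\eps\to0$ as $T\to\infty$.

In Steps 1--4 we fix $T$ and two integers $K,M\ge1$, and we move along the sequence. The symbols $C$, $O$, $o$ may depend on $T,K,M$. The constant $C_0$ depends only on $n$, and $C_K$ depends only on $n$ and $K$. Set
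\[
\rho=\frac{R^2}{Ma},\qquad\text{so that }\ \rho/R\to\infty\ \text{ and }\ 1/\rho=o(a).
\]

\smallskip
\emph{Step 1: the set-up.} Let $e^k$ be the direction of flatness at scale $r=4^kR$, where $r\le200\rho$. For these $k$ we have $8^ka/r=2^ka/R=o(1)$. Every line parallel to $e^k$ within distance $r/2$ of the origin contains a zero of $\phi$ in $B_r$. At this zero, $|e^k\cdot x|\le8^ka$ and $|e^{k+1}\cdot x|\le8^{k+1}a$. The orientations agree, so $|e^{k+1}-e^k|\le C_02^ka/R$. Summing, we find $|e^k-e_n|\le C_02^ka/R$, and hence
\[
|x_n-\phi|\le C_0a(1+|x|/R)^{3/2}\quad\text{on }\Sigma':=\Sigma\cap\overline B_{10\rho}.
\]
The right-hand side is $o(R+|x|)$, so $|x|\le2|x'|+R$ on $\Sigma'$. Therefore
\begin{equation}\label{growth}
|x_n-\phi(x)|\le C_0a\,(1+|x'|/R)^{3/2}\quad\text{on }\Sigma'.
\end{equation}

Define $\chi$ and $\Psi$ by
\[
\chi(0)=0,\qquad\omega\chi'=\eps\Big(\frac\sigma2-S\Big),\qquad\Psi=\phi+\frac{\chi(\phi)}\rho ,
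\]
and put $D=1-|\nabla\Psi|^2$. Then $|\nabla\phi|^2=(1-D)(1+\chi'/\rho)^{-2}$ and $(\omega\chi')'=-\eps\omega$. By \eqref{phi}, on $\Sigma$ we have
\begin{align}
\xi&=\frac{\omega}{2}\Big(1+\frac{\chi'}\rho\Big)^{-2}D+\frac\eps\rho\Big(\frac\sigma2-S(\phi)\Big)+O(\rho^{-2}),\label{xi}\\
\Delta\Psi&=O(|D|)-\frac\eps\rho+O(\rho^{-2}).\label{lap}
\end{align}

Let $L=T+2$, and define
\begin{gather*}
A=\bigcup_{x\in\Sigma'}\overline B_{L+\Psi(x)}(x),\qquad g(z')=\min\{z_n:(z',z_n)\in A\},\\
V(y')=\min_{z'}\Big\{g(z')+\frac{|z'-y'|^2}{2\rho}\Big\}.
\end{gather*}
The set $A$ is compact, so $g$ is lower semicontinuous, with the convention $\min\emptyset=\infty$. We consider only \emph{vertices} $y'\in B'_{KR}$, and we call a minimizing $z'$ a \emph{contact point} for $y'$.

Clearly $g(x')+L\le x_n-\Psi(x)$ for $x\in\Sigma'$. Also $g(z')+L\ge x_n-\Psi(x)$ for some $x\in\Sigma'$ with $|x'-z'|\le2L$. So \eqref{growth} shows that contact points satisfy
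\begin{equation}\label{near}
|z'-y'|\le C_KR/\sqrt M ,
\end{equation}
and that, uniformly for $|Y|<K$,
\begin{equation}\label{Z}
Z^-(Y):=\frac{V(RY)+L}a=\min_{x\in\Sigma'}\Big\{\frac{x_n-\phi(x)}a+\frac M2\Big|\frac{x'}R-Y\Big|^2\Big\}+o(1).
\end{equation}

\smallskip
\emph{Step 2: contact occurs in the interior of the band.} Let $z'$ be a contact point and put $z=(z',g(z'))$. A paraboloid with Hessian $-I/\rho$ touches $A$ from below at $z$. Let $\nu$ be its upward unit normal at $z$. By \eqref{near}, $|\nu'|\le Ca/R$. Put $p=z-\rho\nu$. The ball $B_\rho(p)$ lies below the paraboloid, so
\begin{equation}\label{w}
w:=|\cdot-p|-\Psi-\rho-L\ge0\quad\text{on }\Sigma' .
\end{equation}
Equality holds at the center $x$ of a ball of $A$ that contains $z$, and $x=z+(L+\Psi(x))\nu$. Put $t=\phi(x)$ and $r=|x-p|\in[\rho,\rho+2L]$. We claim that
\begin{equation}\label{int}
|t|<T-1 .
\end{equation}

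We first check the hypothesis of Lemma \ref{ball}. For $0\le s\le3\rho$, flatness gives $\phi(p-se_n)<-T$. By \eqref{w}, the ball $B_r(p)$ contains no point where $\phi=t$, so $\phi<t$ in it. For $0<s\le3\rho$, the closed ball $\overline B_\rho(p-se_n)$ misses $A$. In the same way, this gives $\phi<t$ on $\overline B_r(p-se_n)$. The last center is $-4\rho e_n+o(\rho)$.

By (P), for each large $l$ there is a unit vector $e(l)$ such that $u(l\,\cdot)$ is close to $\operatorname{sign}(e(l)\cdot x)$. These vectors satisfy $e(2l)-e(l)\to0$ as $l\to\infty$, and $e(4\rho)=e_n+o(1)$. Continue the path by segments through the points $-l\,e(l)$ with $l=4\rho,8\rho,16\rho,\dots$. By (P), $\phi<-T$ on the closed balls of radius $r$ along this part of the path, and $u\to-1$ on them at infinity. Lemma \ref{ball} now gives
\begin{equation}\label{tail}
\xi(x)\le nS(t)/\rho .
\end{equation}

Suppose that $t\ge T-1$. For small $s>0$ the point $x-s\nu$ lies in $\Sigma'$, so \eqref{w} gives $\partial_\nu\Psi(x)\ge1$. Thus $D(x)\le0$. Since $\sigma/2-S(t)\le-3\sigma/8$, relation \eqref{xi} yields $\xi(x)<0$, contrary to \eqref{mod}.

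Suppose that $t\le1-T$. Since $\phi<t$ in $B_r(p)$, the vector $\nabla\Psi(x)$ is a nonnegative multiple of $\nu$. If its length exceeded $1$, then for small $s>0$ the point $x+s\nu$ would lie in $\Sigma'$ and violate \eqref{w}. Thus $D(x)\ge0$, and \eqref{xi} yields $\xi(x)\ge\frac32n\tau/\rho-O(\rho^{-2})$. This contradicts \eqref{tail}, because $S(t)\le\tau$. The claim is proved.

\smallskip
\emph{Step 3: curvature and measure of the contact set.} By \eqref{int}, $x$ is an interior minimum point of $w$. Hence at $x$ we have
\[
\nabla\Psi=\nu,\qquad \nabla^2\Psi\le\frac{I-\nu\otimes\nu}{\rho},\qquad\Delta\Psi\ge-\frac{2\eps}\rho ,
\]
where the last inequality comes from \eqref{lap}. In particular $|\nabla^2\Psi|\le C/\rho$, and the trace of $\nabla^2\Psi$ on $\nu^\perp$ is at least $-2\eps/\rho$. Since $\nu\to e_n$, the level set of $\Psi$ through $x$ is locally the graph of a $C^2$ function whose Laplacian at $x'$ is at most $3\eps/\rho$. The translate of this piece of level set by $z-x$ is contained in $A$. So $g$ is touched from above at $z'$ by a $C^2$ function whose Laplacian there is at most $3\eps/\rho$.

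A translate of the same function touches $V$ from above at $y'$. As $V$ is semiconcave, we conclude that
\begin{equation}\label{super}
\Delta Z^-\le3\eps M\quad\text{in }B'_K,\text{ in the sense of distributions.}
\end{equation}

Next let $F\subset B'_{KR}$ be a compact set of vertices, and let $\mathcal C^-(F)$ be the compact set of their contact points. Let $\Gamma$ be the convex envelope of $g+|\cdot|^2/(2\rho)$. Near a contact point $z'$ for $y'$, the function $\Gamma$ lies between an affine function of slope $y'/\rho$ and a $C^2$ function, and both touch it at $z'$. So $\nabla\Gamma(z')=y'/\rho$, and $\nabla\Gamma$ satisfies a pointwise Lipschitz bound at $z'$. Moreover $\Delta\Gamma\le(n-1+3\eps)/\rho$ almost everywhere on $\mathcal C^-(F)$. The area formula and the arithmetic--geometric mean inequality give
\begin{equation}\label{abp}
|F|\le\int_{\mathcal C^-(F)}\det(\rho\nabla^2\Gamma)\le(1+3\eps)^{n-1}|\mathcal C^-(F)| .
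\end{equation}

\smallskip
\emph{Step 4: the zero of $\phi$ over a contact point.} We have
\[
D=\big(\nabla|\cdot-p|+\nabla\Psi\big)\cdot\nabla w .
\]
So \eqref{lap} shows that $|\Delta w|\le C|\nabla w|+C/\rho$ on $\Sigma'$. By \eqref{int}, $B_1(x)\subset\Sigma'$, and the classical Harnack inequality gives $w\le C/\rho$ on $B_{1/2}(x)$. Hence any limit of the translates $u(x+\cdot)$ agrees with a translate of $q(x_n)$ on a ball, and therefore everywhere by unique continuation. In other words,
\begin{equation}\label{lin}
\phi(x+\eta)-t-\eta_n\to0\quad\text{in }C^1_{loc}(\R^n),
\end{equation}
uniformly over all contact points.

Note that $|x'-z'|\le2L|\nu'|\to0$. By \eqref{lin}, $\phi$ has a zero $x^0=(z',h^-(z'))$ within distance $T$ of $x$, and the $\frac12$-neighborhood of the segment $[x,x^0]$ lies in $\Sigma'$. A Harnack chain gives $w(x^0)\le C/\rho$. Since $\Psi(x^0)=0$,
\[
\rho+\nu_n\big(h^-(z')-g(z')\big)=\nu\cdot(x^0-p)\le|x^0-p|\le\rho+L+C/\rho .
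\]
We also have $1-\nu_n\le Ca^2/R^2=o(a)$ and $g(z')\le V(y')$. Thus
\begin{equation}\label{h}
h^-(z')/a\le Z^-(y'/R)+o(1).
\end{equation}

Applying Steps 1--4 to $-u(x',-x_n)$, we obtain upper objects $Z^+$, $\mathcal C^+$ and $h^+$. They satisfy \eqref{near} and \eqref{abp}, the mirror images of \eqref{Z} and \eqref{super}, and $h^+(z')/a\ge Z^+(y'/R)-o(1)$. We claim that
\begin{equation}\label{same}
\begin{gathered}
h^-=h^+\ \text{ at all common contact points,}\\
\text{except for a set of measure }o(R^{n-1}).
\end{gathered}
\end{equation}
By \eqref{lin}, $|h^--h^+|\to\infty$ uniformly on the set where $h^-\neq h^+$. If (U) fails, this set is eventually empty, because $|h^\pm|\le Ca_T$ by \eqref{growth}.

Suppose that (U) holds, and consider the vertical segments $\{z'\}\times(-R,R)$ with $|z'|\le CR$. By (P), each of them carries energy at least $\sigma-o(1)$. Together with (U), this shows that the energy measures rescaled by $R$ converge to $\sigma$ times the area measure on $\{x_n=0\}$. So the average energy of a segment is $\sigma+o(1)$. A segment with $h^-\ne h^+$ carries energy at least $2\sigma-o(1)$ by \eqref{lin}. This proves \eqref{same}.

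\smallskip
\emph{Step 5: the limit $T\to\infty$.} For each large integer $T$, choose one counterexample so far along its sequence that the following holds. We have $a/R\le1/T$ and $R\ge T^2$, and the conclusions above are valid for all $K,M\le T$, with every $o(1)$ at most $1/T$. Now let $T\to\infty$.

Let $\zeta^-(X)$ and $\zeta^+(X)$ be the lower and upper limits of $(x_n-\phi(x))/a$, taken over all $x\in\Sigma$ with $x/R\to(X,0)$. These functions are lower and upper semicontinuous, respectively. By \eqref{growth},
\[
\zeta^-\le\zeta^+,\qquad|\zeta^\pm(X)|\le C_0(1+|X|)^{3/2}.
\]
By \eqref{near}, for each $M$ the functions $Z^\pm$ are locally equi-Lipschitz. Before defining $\zeta^\pm$, we pass to a subsequence along which they converge locally uniformly for every $M$. By \eqref{Z}, the limit of $Z^-$ is
\[
\zeta^-_M(Y)=\min_X\Big\{\zeta^-(X)+\frac M2|X-Y|^2\Big\}.
\]
This function is superharmonic by \eqref{super}, and it increases to $\zeta^-$ as $M\to\infty$. So $\zeta^-$ is superharmonic. Likewise $\zeta^+$ is subharmonic.

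Suppose that $\zeta^-<\zeta^+$ on a set of positive measure. Then there are numbers $\alpha<\beta$, a ball $B'$, and a compact set $F\subset B'$ with $|F|\ge\frac9{10}|B'|$ on which $\zeta^-\le\alpha$ and $\zeta^+\ge\beta$. Fix $K$ with $B'\subset B_K'$. By \eqref{near}, we can then fix $M$ so that both sets $R^{-1}\mathcal C^\pm(RF)$ lie in one ball of measure $\frac{11}{10}|B'|$. By \eqref{abp}, each of them has measure at least $\frac8{10}|B'|$ for large $T$. By \eqref{same}, they have a common point at which $h^-=h^+$. But at that point \eqref{h} and its analogue give $h^-/a\le\alpha+o(1)$ and $h^+/a\ge\beta-o(1)$, a contradiction.

Thus $\zeta^-=\zeta^+$ almost everywhere, and hence everywhere by the mean value inequalities. This function is harmonic, it grows subquadratically, and it vanishes at $0$. So it equals $m\cdot X$ for some $m\in\R^{n-1}$, and
\[
|x_n-(a/R)\,m\cdot x'-\phi|=o(a)\quad\text{on }\Sigma\cap B_R .
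\]
Normalizing the vector $(-am/R,1)$ changes the left-hand side by at most $C_0(a/R)^2(T+a)=o(a)$. Hence $u$ is $(a/8,R/4)$-flat for large $T$. This contradicts the choice of $(a,R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T,\delta,R_0$ as in Proposition \ref{imp}. Put $R=4^jR_0$ and $a=\min\{\delta R,a_T\}$. For large $j$, the hypothesis of the proposition holds. This follows from (P) if $a_T=\infty$, and from (S) otherwise. The hypothesis is inherited by the pair $(a/8,R/4)$. After $j$ steps we find that $u$ is $(2^{-j}\delta R_0,R_0)$-flat.

Letting $j\to\infty$, we obtain $\phi=e\cdot x$ on $\Sigma\cap B_{R_0}$ for some unit vector $e$. This set is a neighborhood of the origin, so $u=q(e\cdot x)$ in $\R^n$ by unique continuation.
\end{proof}

\begin{rem}
Minimality was used only to obtain (P) and (U). So for any double-well potential and in any dimension, a solution with these two properties is one-dimensional; compare \cite{W}. This covers minimizers that have a half-space as one blow-down. Indeed, monotonicity then gives (U). Every other blow-down is therefore a minimizing cone of density one, and hence a half-space.
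\end{rem}

\begin{rem}
Suppose that $W\ge0$ on $\R$ and that $W$ vanishes at exactly two points, as in \cite{S}. By Modica's inequality, a nonconstant bounded solution omits both. So every bounded solution that tends uniformly to the two wells as $x_n\to\pm\infty$ falls under (i).
\end{rem}

\begin{rem}
Part (iii) keeps Savin's assumption that the limits are constant. We do not know whether it can be dropped for general $W$ when $4\le n\le8$.
\end{rem}

\section{Further problems: systems}\label{sec3}

For maps $v:\R^n\to\R^m$, a \emph{minimizer} is a map that minimizes $J$ on every ball among all maps with the same boundary values.

\subsection{A single well}
\begin{thm}\label{thmV}
There is $W\in C^\infty(\R^9)$, with $W(0)=0$, $W>0$ elsewhere and $W\to1$ at infinity, that has a nonconstant bounded minimizer $v:\R^2\to\R^9$. It satisfies $J(v;B_R)=o(R)$.
\end{thm}

\begin{proof}
\emph{Step 1: the potential.} Write points of $\R^9=\R\times\mathbb C^4$ as $u=(u_0,\dots,u_4)$. Fix $\kappa\in C_c^\infty((-1,1);[0,1])$ with $\kappa=1$ on $[-\frac34,\frac34]$. For $s\ge1$ and $\theta\in\R/2\pi\mathbb Z$, put
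\[
\Phi(s,\theta)=\frac1s\Big(1,\ e^{i\theta},\ e^{is^2},\ \sum_{k\text{ even}}\kappa(s-k)e^{ik^2\theta},\ \sum_{k\text{ odd}}\kappa(s-k)e^{ik^2\theta}\Big).
\]
Then $|\partial_\theta\Phi|\le Cs$. For $0<u_0<1$ and $u_1\ne0$, define
\[
s=1/u_0,\qquad\theta=\arg u_1,\qquad G=10s\,|u-\Phi(s,\theta)| .
\]
Let $N$ be the open tube $\{G<1\}$. On $N$ we have $1/s\le|u|\le3/s$.

Let $\lambda$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $\psi=1-\lambda(G)\lambda(3-s)$ on $N$, and $\psi=1$ elsewhere. Define
\[
W=(1-\psi)\exp(-e^s)+\psi\,\beta(|u|),\qquad\beta(\tau)=\exp\big(-\log^2(1+1/\tau)\big),
\]
and $W(0)=0$. Each derivative of $\psi$ is bounded by a power of $1/|u|$, and both exponentials vanish to infinite order at the origin. So $W$ is smooth. It is positive away from the origin and radially increasing for $|u|\ge3$. Since $\exp(-e^s)\le\beta(|u|)$ on $N$,
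\begin{equation}\label{comp}
W\le\exp(-e^s)+\psi\beta(|u|)\le2W\quad\text{on }N .
\end{equation}

\smallskip
\emph{Step 2: the tube is long and wide.} On $N$, $\arg u_2$ has a continuous determination $\alpha$ with $|\alpha-s^2|\le0.11$. Since $|u_2|\ge0.9/s$, we have $|\nabla\sqrt\alpha|\le1$. Also $|\sqrt\alpha-s|\le0.06$. Hence
\begin{equation}\label{osc}
\operatorname{osc}s\le\ell+0.12\quad\text{along any path of length $\ell$ in }N .
\end{equation}
If $\ell\le\frac1{10}$, there is therefore an integer $k$ with $|s-k|<\frac34$ along the path. One of $u_3,u_4$ then stays within $1/(10s)$ of $e^{ik^2\theta}/s$. So $k^2\theta$ changes by at most $Ck$, and $\theta$ changes by at most $C/k$.

The \emph{degree} of a loop in $N$ is the winding number of $\theta$. Cutting a loop of degree $d$ into pieces of length at most $\frac1{10}$, we get $|d|\le C(\ell+1)/\min s$. Together with \eqref{osc}, this gives
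\begin{equation}\label{deg}
|d|+\max s\le C(\ell+1)\quad\text{for loops of length $\ell$ and degree }d\neq0 .
\end{equation}

\smallskip
\emph{Step 3: winding rectangles.} Put $s_r=\log\log r$. For large $r$, we have $W(\Phi(s,\theta))\le r^{-2}$ whenever $s\ge s_r$. Let $v=v_R$ minimize $J$ on $\Omega=[-R,R]^2$ with boundary values $\Phi(s_R,\arg x)$. By truncation, $|v|\le3$. Elliptic estimates, with odd reflection across the sides after the boundary datum is subtracted, bound $v$ in $C^{1,1/2}(\Omega)$ independently of $R$. Write $f=\frac12|\nabla v|^2+W(v)$.

A closed rectangle $Q\subset\Omega$, with sides parallel to the axes, has \emph{size} $r$ if its side lengths lie in $[r,2r]$. For such a rectangle put
\[
b(Q)=r\int_{\partial Q}f,
\]
where the normal derivative is omitted on $\partial\Omega$. We call $Q$ \emph{winding} if $v|_{\partial Q}$ is a loop in $N$ of degree $d\ne0$, and $b(Q)\le s_r^5$. For any rectangle on whose boundary $v$ is a loop in $N$ of degree $d\neq0$, estimate \eqref{deg} gives
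\begin{equation}\label{db}
|d|+\max_{\partial Q}s(v)\le C\big(1+\sqrt{b(Q)}\big).
\end{equation}
For large $R$ the square $\Omega$ is winding, with size $R$. We claim that there is $r_0$, independent of $R$, such that
\begin{equation}\label{claim}
\begin{gathered}
\text{every winding rectangle of size $r\ge r_0$ contains}\\
\text{a winding rectangle of size }r'\in[r^{1/2},r^{9/10}].
\end{gathered}
\end{equation}
Let $Q$ be winding, of large size $r$ and of degree $d$.

\emph{(a) An upper bound.} We show that
\begin{equation}\label{up}
J(v;Q)\le C|d|\,s_r^2\log r\le\log^2r .
\end{equation}
After a uniformly bi-Lipschitz change of variables, we may build the competitor on the disc $B_r\subset\mathbb C$. By reflection we may assume $d>0$. Put $\vartheta(z)=\arg\big(z^d-(r/16)^d\big)$. Across the three dyadic annuli between $\partial B_r$ and $\partial B_{r/8}$, we deform the boundary loop in three stages.
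\begin{itemize}
\item Move each value $u$ along a segment to $\Phi(s(u),\theta(u))$. This fixes $s$ and $\theta$, and it does not increase $\psi$. It changes $\beta(|u|)$ by at most a factor $Cs^C$.
\item Raise $s$ linearly to the constant $\max\{s_r,\max_{\partial Q}s(v)\}$.
\item Interpolate linearly from these values of $(s,\theta)$ to $(s_r,\vartheta)$.
\end{itemize}
By \eqref{comp}, in the first two stages $W$ is at most $Cs^C$ times its boundary value. In the third stage it is at most $r^{-2}$. By \eqref{db}, the three annuli together cost at most a fixed power of $s_r$.

In $B_{r/8}$ we use $\Phi(s_r,\vartheta)$, except in the unit discs around the $d$ singular points, where we interpolate radially to $0$. At distance $\tau$ from the nearest singular point we have $|\nabla\vartheta|\le1/\tau+Cd^2/r$. So the cost is at most $Cds_r^2\log r$ plus a fixed power of $s_r$. This proves \eqref{up}.

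\emph{(b) The set where $v$ leaves the tube.} Call $x\in Q$ \emph{good} if
\[
J(v;Q\cap B_\tau(x))\le\tau r^{-1/8}\quad\text{for all }\tau>0 .
\]
Since $f\le C$, this can fail only for $\tau\ge cr^{-1/8}$. By Vitali's lemma and \eqref{up}, the remaining points are covered by at most $Cr^{1/4}\log^2r$ open discs centered in $Q$, with radii adding up to at most $Cr^{1/8}\log^2r$. We enclose these discs in concentric squares whose half-sides are at least $1$ and add up to at most $r^{3/10}$.

We show that $v(x)\in N$ at every good interior point $x$. The definition, the bound $f\le C$ and \eqref{up} give
\[
\int_Q\frac{f(y)}{|x-y|}dy\le Cr^{-1/8}\log r,\qquad\int_Q\frac{|\nabla v(y)|}{|x-y|}dy\le C(\log r)^{3/2}.
\]
Using polar coordinates, we find a segment from $\partial Q$ to $x$ on which the integrals of $f$ and $|\nabla v|$ satisfy the same bounds. Prolong it by a unit piece of $\partial Q$. The resulting path $\gamma$ satisfies $\int_\gamma f\le r^{-1/10}$.

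Follow the segment starting from $\partial Q$. By \eqref{osc} and \eqref{db}, we have $s(v)\le\log^2r$ as long as $v$ stays in $N$. Suppose there is a first exit point. Since $v$ is Lipschitz, there is a piece of $\gamma$ of length $(\log r)^{-C}$ next to that point on which $\psi(v)=1$ and $|v|\ge\frac12\log^{-2}r$. Then $\int_\gamma f\ge\exp(-Cs_r^2)>r^{-1/10}$, a contradiction.

\emph{(c) Growing squares.} We use the construction of \cite{J,San}. Dilate the squares about their centers in proportion to a parameter $t\ge1$. Whenever two squares meet, replace them by the square whose half-side is the sum of their half-sides, centered at the correspondingly weighted mean of their centers. This square contains both.

We obtain families $\mathcal S(t)$ of disjoint squares $P$, centered in $Q$, with half-sides $r_P\in[t,tr^{3/10}]$. By the coarea formula,
\[
\int_1^\infty\sum_{P\in\mathcal S(t)}r_P\int_{\partial P\cap\operatorname{int}Q}f\ \frac{dt}t\le J(v;Q).
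\]
By \eqref{up}, there is $t\in[r^{1/2},r^{3/5}]$ for which the sum is at most $C|d|s_r^2$. For this $t$, each rectangle $P\cap Q$ has size $r_P\in[r^{1/2},r^{9/10}]$, and
\[
\sum_Pb(P\cap Q)\le C|d|s_r^2+r^{-1/10}b(Q)\le C|d|s_r^2 .
\]
By (b), $v$ maps the boundaries of these rectangles, and the rest of $Q$, into $N$. So their degrees $d_P$ add up to $d$. Hence for some $P$ we have $d_P\ne0$ and $b(P\cap Q)\le C|d_P|s_r^2$. By \eqref{db}, this implies $b(P\cap Q)\le Cs_r^4\le s_{r_P}^5$. The claim \eqref{claim} is proved.

\smallskip
\emph{Step 4: the limit $R\to\infty$.} Starting from $\Omega$ and iterating \eqref{claim}, we obtain nested winding rectangles, the last of which has size between $\sqrt{r_0}$ and $r_0$. Translate so that the origin lies on the boundary of the last one. By \eqref{db},
\begin{equation}\label{core}
|v_R(0)|\ge c>0,\quad\text{with $c$ independent of }R .
\end{equation}
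Along a subsequence, the domains converge to a plane, half-plane or quadrant $\Omega_\infty$, and $v_R\to v$ in $C^1_{loc}$. We have $v(0)\ne0$, and $v=0$ on $\partial\Omega_\infty$.

By \eqref{db}, winding rectangles of bounded size do not meet $\partial\Omega$ when $R$ is large. So a diagonal argument gives rectangles $Q_j\ni0$ in $\Omega_\infty$, with sizes tending to infinity, such that $\int_{\partial Q_j}f\to0$. Here $f$ includes the full gradient.

Suppose that $\Omega_\infty\ne\R^2$. Then a side of each $Q_j$ passes between the origin and a fixed side of $\Omega_\infty$. In the limit we obtain a segment on which $v=0$ and $\nabla v=0$. Since $|\Delta v|\le C|v|$, uniqueness for the Cauchy problem gives $v\equiv0$, a contradiction.

Hence $v$ is a bounded minimizer on $\R^2$. It is nonconstant, because $0$ is the only constant minimizer.

Finally, comparison with $0$ gives $J(v;B_R)\le CR$. As $W$ vanishes only at $0$, it follows that $\int_{B_{2R}}|v|^2=o(R^2)$. So some annulus of unit width in $B_{2R}\setminus B_R$ satisfies $\int(|\nabla v|^2+|v|^2)=o(R)$. Cutting $v$ off to $0$ across this annulus, and using $W(u)\le C|u|^2$, we get $J(v;B_R)=o(R)$.
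\end{proof}

\begin{rem}
The boundary values of $v_R$ tend uniformly to the well, while \eqref{core} holds. So the asymptotic maximum principle of \cite{S}, which is valid on intervals for general potentials, fails on squares. Theorem \ref{thmV} also shows that the Liouville property studied in \cite{S2} needs some assumption beyond the uniqueness of the zero of $W$.
\end{rem}

\subsection{Two wells}
\begin{cor}
There is a smooth potential $\widetilde W\ge0$ on $\R^{10}$ with exactly two zeros $a_\pm$ and with $\liminf_{|u|\to\infty}\widetilde W>0$, whose minimizing heteroclinic connection is unique up to translation, such that for every $n\ge2$:
\begin{itemize}
\item[(i)] there is a nonconstant bounded minimizer on $\R^n$ with energy $o(R^{n-1})$ in $B_R$;
\item[(ii)] there is a bounded minimizer $U$ on $\R^n$ that is not one-dimensional, although $U(R\,\cdot)\to a_\pm$ in $L^1_{loc}(\{\pm x_n\ge0\})$ as $R\to\infty$.
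\end{itemize}
\end{cor}

\begin{proof}
With $W$ and $v$ from Theorem \ref{thmV}, put
\[
\widetilde W(u,w)=W(u)+\tfrac14(1-w^2)^2 .
\]
The energy decouples, so the minimizing connections are the translates of $(0,\tanh(t/\sqrt2))$. By Fubini's theorem, a minimizer remains a minimizer when dummy variables are added. For (i) take $(v(x_1,x_2),1)$. For (ii) take
\[
U(x)=\big(v(x_1,x_2),\tanh(x_n/\sqrt2)\big).
\]
The map $v$ is not one-dimensional, since it is nonconstant and has sublinear energy growth. We saw above that $v(R\,\cdot)\to0$ in $L^2_{loc}$.
\end{proof}

\begin{rem}
The wells in these examples vanish to infinite order, and we have not tried to lower the dimension of the target. We do not know whether such examples exist with a real analytic potential.
\end{rem}

\end{document}
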